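\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\gl}{\mathfrak{gl}(1|1)}
\newcommand{\AKh}{\mathrm{AKh}_{odd}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\CF}{\widehat{CF}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}

\title[Odd annular Khovanov homology and knot Floer homology]{A $\mathfrak{gl}(1|1)$-equivariant spectral sequence from odd annular Khovanov homology to knot Floer homology}
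\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that knot Floer homology over $\Z$ is a representation of the Lie superalgebra $\gl$, and we construct an equivariant spectral sequence over $\Z$ from the odd annular Khovanov homology of a link to the knot Floer homology of the lifted axis in its double-branched cover. This answers a question of Grigsby and Wehrli.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{OS05}, Ozsv\'ath and Szab\'o connected Khovanov's link homology \cite{K} with Heegaard Floer theory. Write $Y(L)$ for the double-branched cover of a link $L\subset S^3$, with its orientation reversed. With $\Z_2$ coefficients, they found a spectral sequence from the Khovanov homology of $L$ to $\HF(Y(L)\# S^1\times S^2)$. If $L$ lies in the complement of an unknotted axis $B$, then both theories acquire a filtration. Roberts \cite{Rob} and Grigsby-Wehrli \cite{GW10} showed that the filtrations match, so that annular Khovanov homology \cite{APS} converges, again modulo $2$, to the knot Floer homology of the preimage $\widetilde B\subset Y(L)$.

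In \cite{ORS}, Ozsv\'ath, Rasmussen and Szab\'o introduced odd Khovanov homology and conjectured that it is the second page of an integral lift of the first of these spectral sequences. Scaduto \cite{Sca} and Daemi \cite{Dae} proved gauge-theoretic analogues. Qiu and Ye \cite{QY} recently proved the conjecture itself, by way of monopole Floer homology. Their spectral sequence does not involve an axis, and they leave open a construction within Heegaard Floer theory. On the annular side, Grigsby and Wehrli \cite{GW} defined odd annular Khovanov homology, $\AKh(L)$, and found an action of $\gl$ on it. They asked \cite[Question~1]{GW} whether $\gl$ also acts on the knot Floer homology of $L\cup B\subset S^3$ and of $\widetilde B\subset Y(L)$, and how the second of these actions would be related to theirs.

The purpose of this paper is to answer both parts of their question. We first show that two basepoint maps generate an action of $\gl$ on integral knot Floer homology (Subsection~\ref{subs:action}, Theorem~\ref{thm:action}). Our main result (Subsection~\ref{subs:ss}, Theorem~\ref{thm:main}) is that, for every annular link $L$, there is a spectral sequence of $\gl$ representations
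\[
\AKh(L;\Z)\ \Longrightarrow\ \HFK(Y(L),\widetilde B;\Z),
\]
where $\widetilde B$ carries the four lifts of two basepoints on $B$. To our knowledge, no such spectral sequence was known outside characteristic $2$, even without the action, and the equivariance is new in every characteristic. We also prove a filtered version (Theorem~\ref{thm:filtered}). Forgetting the filtration gives a Heegaard Floer proof of the Ozsv\'ath-Rasmussen-Szab\'o conjecture in its unreduced form, together with compatibility with the action of first homology.

We build on the following earlier work:
\begin{itemize}
\item Signs in Floer homology come from the canonical orientations of Abouzaid and Manolescu \cite{AM}. They observed that the surgery triangle has to be twisted, and that this can be done without changing its three groups. We twist a whole cube of surgeries at once, using a quadratic form on the Heegaard surface.
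\item Modulo $2$, the basepoint maps and the relations among them were studied by Sarkar, Baldwin, Levine and Zemke \cite{Sar,BL,BLS,Zem17}. Theorem~\ref{thm:action} is an integral form of those relations.
\item The cube of surgeries follows \cite{OS05,Rob,GW10}. Modulo $2$, Hedden and Ni \cite{HN} showed that first homology acts on it.
\end{itemize}

The main obstacle is to recognize the signs on the first page. On certain faces of the odd Khovanov cube both compositions vanish, and the signs on such a face are fixed by a convention that is invisible in the face itself. We show that, once the diagram has been enlarged by Reidemeister II moves, the equation $\partial^2=0$ forces this convention (Lemma~\ref{lem:rigid}). This lets us identify the first page without computing the sign of any edge map.

We do not address the following.

\begin{question}
Are the pages $E_r$, $r\geq 3$, invariants of the annular link? For $L\cup B\subset S^3$, is the action of Theorem~\ref{thm:action} related to the categorical action on tangle Floer homology constructed in \cite{EPV}?
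\end{question}

\section{Preliminaries on odd Khovanov homology and Floer homology}

In this section, we fix notation and prove two lemmas about signs. Coefficients are in $\Z$ unless we name another commutative ring $R$.

\subsection{Representations of $\gl$}\label{subs:reps}
The Lie superalgebra $\gl$ has odd generators $e,f$ and even generators $h_+,h_-$. Its nonzero brackets are $[e,f]_s=h_+$, $[h_-,e]_s=2e$ and $[h_-,f]_s=-2f$. By a \emph{representation of level $m$} we mean a graded $R$-module $M=\bigoplus_k M_k$, whose \emph{weights} $k$ all have the same parity, with maps $e\colon M_k\to M_{k+2}$ and $f\colon M_k\to M_{k-2}$ satisfying
\[
e^2=f^2=0,\qquad ef+fe=m.
\]
Here $h_+$ acts by $m$, $h_-$ acts by $k$, and the superdegree is $\lfloor k/2\rfloor$ modulo $2$. Conjugation by $(-1)^{\lfloor k/2\rfloor}$ shows that negating both $e$ and $f$ gives an isomorphic representation.

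\subsection{The odd annular Khovanov complex}\label{subs:akh}
Let $L\subset S^3-B$ be a nonempty annular link, with a diagram $\cD$ on a sphere $S^2$ that meets $B$ in two points $\XX$ and $\OO$. Let $\cX$ be the set of crossings, and let $m\in\{0,1\}$ be the parity of the winding number of $L$. For $I\in\{0,1\}^{\cX}$, let $V(I)$ be the free abelian group on the circles of the resolution $I$, and put $F(I)=\Lambda^*V(I)$.

An edge of the cube that merges two circles carries the map $F_M$ induced by identifying them. An edge that splits a circle into $a_1$ and $a_2$ carries the map $F_\Delta(\omega)=(a_1-a_2)\wedge\omega$, where the order of $a_1,a_2$ is set by an arrow at the crossing. The differential $\partial$ is a signed sum of these maps.

Call a $2$-face a \emph{ladybug} if its first two edges are splits and its last two are merges. On a ladybug both compositions vanish. On any other $2$-face they are nonzero and agree up to sign. An \emph{edge assignment} \cite{ORS} is a choice of signs for which $\partial^2=0$ and for which the products of the four signs around the ladybugs follow one of two rules, called type X and type Y. All we need to know about these rules is that both can be satisfied and that they prescribe opposite values on every ladybug.

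A circle is \emph{essential} if it separates $\XX$ from $\OO$, and \emph{trivial} otherwise. If the resolution has $n_e$ essential circles, a monomial containing $\ell_e$ of them has weight $k=n_e-2\ell_e$. Then $\partial=\partial_0+\partial_-$, where $\partial_0$ preserves $k$ and $\partial_-$ lowers it by $2$. The homology of $\partial_0$ is $\AKh(L)$.

List the essential circles as $a_1,\dots,a_{n_e}$, starting next to $\XX$, and put $b_I=a_1-a_2+\dots\pm a_{n_e}$. For a circle $a$, let $\langle a\rangle$ be $1$ if $a$ is essential and $0$ otherwise. The action of \cite{GW} is given by
\begin{equation}\label{eq:GW}
f(\omega)=\omega\wedge b_I,\qquad e(1)=0,\qquad e(\omega\wedge a)=\langle a\rangle\,\omega-e(\omega)\wedge a.
\end{equation}
These maps commute with $\partial_0$ and define a representation of level $m$. The paper \cite{GW} works over $\C$, but its formulas and its proof of invariance are integral.

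\begin{remark}
Rotating each meridian disk of $S^3-B$ through $\pi$ is an isotopy whose effect is to reflect every resolution. This exchanges types X and Y (compare \cite{SSS}) and multiplies $b_I$ by $(-1)^{m+1}$. So the two types give the same representation, except that the sign of $f$ changes when $m=0$. At level $0$ this sign is a convention, and it may equally be changed in \eqref{eq:ef} below.
\end{remark}

\subsection{Rigidity of edge assignments}

\begin{lemma}\label{lem:rigid}
Every diagram $\cD$ can be enlarged, by annular Reidemeister II moves that add crossings, to a diagram $\cD^+$ for which every choice of signs satisfying $\partial^2=0$ is an edge assignment.
\end{lemma}

\begin{proof}
First make the projection connected, with at least one crossing. Let $G$ be its Tait graph, which has a vertex for each black region of a checkerboard coloring and an edge for each crossing. Call an edge positive if its $1$-resolution joins the black regions, and negative otherwise.

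A Reidemeister II move across a black region splits a vertex into two vertices joined by a path. We use such moves to remove all loops. A move across a white region adds two parallel edges of opposite signs. We use such moves to remove all cut vertices, and then to add a pair alongside every edge. In the resulting graph, any two edges lie on a common cycle, and every edge $c$ has a parallel edge $\bar c$ of the opposite sign.

A resolution is a spanning subgraph of $G$, and its number of circles is the sum of the Betti numbers of that subgraph. A face of the cube determines a minor of $G$: among the edges that are constant on the face, contract those that are present and delete the others. If the two edges in the minor of a $2$-face do not form a cycle of length two, each changes the number of circles independently of the other. If they do, there is one circle fewer when exactly one of them is present than when neither or both are. Hence a $2$-face is a ladybug precisely when its two edges have opposite signs and form a cycle of length two in its minor.

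Let $\epsilon$ be a choice of signs with $\partial^2=0$, and let $\epsilon_X$ be an edge assignment of type X. The coboundary $\tau$ of $\epsilon\epsilon_X$ is a $\{\pm1\}$-valued $2$-cocycle, equal to $1$ on all faces other than ladybugs. We must show that it is constant on ladybugs.

A face in the directions $c,\bar c$ is a ladybug precisely when the other edges that are present do not connect the endpoints of $c$. This condition survives the deletion of an edge $g$. Consider the $3$-cube in the directions $c,\bar c,g$ that joins two such ladybugs. In its minor $g$ is not parallel to $c$, so none of its other four faces is a ladybug. Thus $\tau$ takes a single value $\lambda(c)$ on all ladybugs in the directions $c,\bar c$.

Now take a ladybug in the directions $c,g$, with $g\neq\bar c$. The edge $\bar c$ is absent there, since otherwise $c$ would be a loop in the minor. The $3$-cube in the directions $c,\bar c,g$ therefore has three parallel edges as its minor, and $\bar c$ and $g$ have the same sign. It contains exactly two ladybugs: the given one, and one in the directions $c,\bar c$. So $\tau=\lambda(c)$ on every ladybug that has $c$ among its directions.

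Finally, two edges $c,g$ of opposite signs lie on a cycle. Contracting the rest of this cycle and deleting all other edges produces a ladybug, so $\lambda(c)=\lambda(g)$. Since both signs occur, $\lambda$ is constant.
\end{proof}

Each pair of new crossings has a resolution that undoes the move, so the cube of $\cD$ is a face of the cube of $\cD^+$.

\subsection{Knot Floer complexes over $\Z$}\label{subs:floer}
Let $K$ be an oriented link in a closed oriented $3$-manifold $Y$, with alternating basepoints $\bw=(w_1,\dots,w_\ell)$ and $\bz=(z_1,\dots,z_\ell)$. Let $(\Sigma,\ba,\bb,\bw,\bz)$ be a Heegaard diagram for it \cite{OS08}. All diagrams and multi-diagrams are taken to be admissible with respect to both $\bw$ and $\bz$.

Orientations and Spin structures on the Heegaard tori give $\Z_2$-gradings, and they orient the moduli spaces of holomorphic polygons compatibly with gluing \cite{FOOO,Sei08,AM}. Let $\mu^r$ be the signed count of rigid $(r+1)$-gons, where a polygon in the class $\psi$ has coefficient $\prod_i u_i^{n_{w_i}(\psi)}v_i^{n_{z_i}(\psi)}$. Write $d=\mu^1$. Every disk or sphere bubble covers both a $w_i$ and a $z_j$. So over the ring
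\[
\cR=\Z[u_1,\dots,u_\ell,v_1,\dots,v_\ell]/(u_iv_j\text{ for all }i,j)
\]
we have the $A_\infty$ relations
\begin{equation}\label{eq:Ainfty}
\sum(-1)^{|x_1|+\dots+|x_i|-i}\,\mu\bigl(x_r,\dots,\mu(x_{i+j},\dots,x_{i+1}),x_i,\dots,x_1\bigr)=0.
\end{equation}
Unless we say otherwise, each torus has its Lie group Spin structure. Setting all variables to zero and taking homology gives $\HFK(Y,K)$. We will use the following facts.

\smallskip
\noindent(H1) \emph{Invariance.} Abouzaid and Manolescu prove the invariance of the hat and minus versions of this theory \cite[Theorem~1.3]{AM}. We use the result at chain level. When all $v_i=0$, the usual maps associated to isotopies, handleslides and stabilizations are homotopy equivalences over $\Z[u_1,\dots,u_\ell]$. Exchanging $\bw$ and $\bz$ gives the same statement when all $u_i=0$, and the two maps agree when all variables vanish. If $\ell=1$, their construction of $CF^-$ also gives $d^2=0$ before any variable is specialized.

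\smallskip
\noindent(H2) \emph{Homology action} (see \cite{OS04}, and \cite{Ni,Zem15} for paths). Let $\zeta$ be a path in $\Sigma$ with endpoints in $\bw$. Normalize intersection numbers so that, for a domain $P$, the number $\partial P\cdot\zeta$ is the multiplicity of $P$ at the end of $\zeta$ minus its multiplicity at the start. Define $X_\zeta$ like $d$, with the extra factor $\partial_\alpha\psi\cdot\zeta$. This factor is additive under gluing. So, when all $u_i=0$, the map $X_\zeta$ anticommutes with $d$ and commutes up to homotopy with the maps in (H1). If $\ell=2$, then setting $u_i=0$ and $v_i=1$ gives $\CF(Y,\bw)=\CF(Y\#S^1\times S^2)$, and the $X_\zeta$ induce the usual action of $\Lambda^*H_1(Y,\bw)=\Lambda^*H_1(Y\#S^1\times S^2)$ on its homology. If $Y$ is a connected sum of copies of $S^1\times S^2$, this module lies in the torsion $\mathrm{Spin}^c$ structure and is freely generated by a class of top Maslov degree. One sees this by taking $\bb$ to be a Hamiltonian translate of $\ba$.

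\smallskip
\noindent(H3) \emph{Weights.} A Seifert surface $S$ for a sublink of $K$ determines an Alexander grading. Let $k$ be twice this grading, normalized so that the ranks of $\HFK$ are symmetric about $k=0$. A class $\psi$ from $x$ to $y$ satisfies $k(x)-k(y)=2(n_{\bz}(\psi)-n_{\bw}(\psi))$, where only basepoints on $\partial S$ are counted. The same formula holds for the polygons associated to surgeries disjoint from $S$ \cite{Rob,GW11,Zem19}.

\smallskip
The surgery triangle requires other Spin structures. Choose a function $q\colon H_1(\Sigma;\Z_2)\to\Z_2$ with $q(\xi+\eta)=q(\xi)+q(\eta)+\xi\cdot\eta$. Give an attaching curve $\gamma$ its Lie group Spin structure if $q(\gamma)=0$ and its bounding one if $q(\gamma)=1$. We call the product structure on a Heegaard torus its \emph{$q$-structure}.

\begin{lemma}\label{lem:twist}
For any pair $\ba,\bb$, the counts of strips defined by the $q$-structures differ from those defined by the Lie group structures only by changing the signs of some generators.
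\end{lemma}

\begin{proof}
The two structures on $\TT_\alpha$ differ by the class in $H^1(\TT_\alpha;\Z_2)$ whose value on $\alpha_i$ is $q(\alpha_i)$. The $\alpha_i$ are disjoint, so $q$ is additive on their span. Hence this class takes the value $q(\xi)$ on any loop with image $\xi\in H_1(\Sigma;\Z_2)$. The same holds for $\TT_\beta$.

The count in a class $\psi\in\pi_2(x,y)$ thus changes by a sign $\chi(\psi)$, which is multiplicative under concatenation and equals $(-1)^{q(\partial_\alpha\psi)+q(\partial_\beta\psi)}$ when $x=y$. In that case $\partial_\alpha\psi+\partial_\beta\psi$ is a boundary, so $\chi(\psi)=1$. It follows that $\chi(\psi)=s(x)s(y)$ for some signs $s$.
\end{proof}

\section{Knot Floer homology as a $\gl$ module}

\subsection{Definition and invariance of the $\gl$ action on $\HFK$}\label{subs:action}
Set all variables except $u_1$ and $v_1$ to zero, and expand
\[
d=d_0+u_1\Phi+v_1\Psi+(\text{terms of degree at least }2).
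\]
Since $d^2=0$ over $\cR$, the maps $\Phi$ and $\Psi$ anticommute with $d_0$. Hence they act on $\HFK(Y,K;R)$. If $G=G_0+u_1G_1+\cdots$ is a chain map to another such complex, then the coefficient of $u_1$ in $Gd=d'G$ reads
\begin{equation}\label{eq:natural}
G_0\Phi-\Phi'G_0=d_0'G_1-G_1d_0,
\end{equation}
and similarly for $\Psi$. By (H1), both actions are preserved under Heegaard moves.

Let $\omega_\alpha$ be the sum of the monomials $u_iv_j$ for which $w_i$ and $z_j$ lie in the same component of $\Sigma-\ba$. Define $\omega_\beta$ likewise.

\begin{lemma}\label{lem:curvature}
There is an integer $\nu$, depending only on $\ell$ and the genus of $\Sigma$, such that $d^2=\nu(\omega_\beta-\omega_\alpha)$. If $\ell=2$, then $\nu$ is a sign $\kappa$ independent of the genus. In that case, if $\zeta$ runs from $w_1$ to $w_2$ and we set $u_2=0$ and $v_1=v_2=1$, then
\[
dX_\zeta+X_\zeta d=\kappa u_1.
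\]
\end{lemma}

\begin{proof}
For $\ell=1$ this is contained in (H1). Let $\ell\geq2$. Apart from broken strips, the ends of the moduli spaces of index two are boundary degenerations whose domain is a component $P$ of $\Sigma-\ba$ or of $\Sigma-\bb$ \cite[Section~5]{OS08}. The two tori contribute with opposite signs \cite{FOOO}. Thus $d^2$ has the stated form, except that a priori the monomial of $P$ carries its own coefficient $\nu(\ba,P)$ or $\nu(\bb,P)$. Up to a universal sign, this is the count of disks with domain $P$ through a generic point of the torus.

These counts are invariant under orientation-preserving diffeomorphisms of $\Sigma$, which preserve Lie group structures. Next, let $\ba'$ be obtained from $\ba$ by a handleslide missing $\bw$, and place each $z_i$ next to $w_i$. The coefficient of $u_iv_i$ in $d^2$ shows that $\nu(\ba,P)-\nu(\ba',P')$ annihilates $\HFK(\ba,\ba')$, where $P$ and $P'$ contain $w_i$. By (H1) this group is the homology of a torus, so the two counts agree. Any two pairs consisting of an attaching system and a complementary component are related by handleslides and a diffeomorphism. This proves the first statement.

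The unknot in $S^3$ with four basepoints has a diagram of genus zero, with two generators and one basepoint in each of the four bigons. There $\Phi\Psi+\Psi\Phi$ is a sign $\kappa$. By \eqref{eq:natural}, the same holds on homology for every diagram of this unknot. Number the basepoints so that $u_1v_1$ occurs in $\omega_\beta$. The coefficient of $u_1v_1$ in $d^2$ then shows that $\Phi\Psi+\Psi\Phi$ is homotopic to $\nu$. Hence $\nu=\kappa$ in every genus.

For the last formula, count the same ends with the extra factor $\partial_\alpha\psi\cdot\zeta$. This factor is $0$ for $\beta$-degenerations and $-1$ for the $\alpha$-degeneration covering $w_1$.
\end{proof}

Suppose that $w_1$ and $z_1$ lie on $\partial S$ and in the same component of $\Sigma-\bb$. We consider two cases:
\begin{itemize}
\item[(a)] $w_1$ and $z_1$ are the only basepoints on their component of $K$, and we put $m=0$;
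\item[(b)] $K$ is a knot with four basepoints, and we put $m=1$.
\end{itemize}
Let $\sigma(x)=(-1)^{|x|}x$, where $|x|$ is the Floer degree modulo $2$, and define
\begin{equation}\label{eq:ef}
e=-\kappa\,\Phi\sigma,\qquad f=\Psi\sigma.
\end{equation}
Because of the factor $\sigma$, these maps commute with $d_0$.

\begin{theorem}\label{thm:action}
In cases {\rm(a)} and {\rm(b)}, the weight $k$ and the maps $e,f$ make $\HFK(Y,K;R)$ a $\gl$ representation of level $m$. Its isomorphism type does not depend on the Heegaard diagram.
\end{theorem}

\begin{proof}
By (H3), $e$ raises the weight by $2$ and $f$ lowers it by $2$. The coefficients of $u_1^2$, $v_1^2$ and $u_1v_1$ in $d^2$ are $0$, $0$ and $\kappa m$, by Lemma~\ref{lem:curvature}. So on homology $\Phi^2=\Psi^2=0$ and $\Phi\Psi+\Psi\Phi=\kappa m$. Since $\sigma$ anticommutes with $\Phi$ and $\Psi$, this gives $e^2=f^2=0$ and $ef+fe=m$. Invariance follows from \eqref{eq:natural}. A shift of the Floer degree negates both $e$ and $f$, which is harmless by Subsection~\ref{subs:reps}.
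\end{proof}

Case (a) includes both kinds of links in \cite[Question~1]{GW}. For $L\cup B\subset S^3$ we let $S$ be a disk bounded by $B$, and for $\widetilde B\subset Y(L)$ we let $S$ be its preimage.

\subsection{A cube of resolutions for the lifted axis}\label{subs:cube}
Return to the setting of Subsection~\ref{subs:akh}. For $I\in\{0,1,2\}^{\cX}$, let $L_I$ be the link obtained by resolving each crossing $c$ according to $I_c$, where $I_c=2$ means that the crossing is kept. The manifolds $Y_I=Y(L_I)$ are Dehn fillings of a single manifold $Y^\circ$, the double-branched cover of the complement of small balls around the crossings. With our orientation, the slopes $0,1,2$ on each boundary torus form a surgery triad in this cyclic order \cite{OS05}. The preimage $S\subset Y^\circ$ of a disk bounded by $B$ and missing the balls defines weights for every $I$.

The points $\XX$ and $\OO$ divide $B$ into an arc above $S^2$ and an arc below it. Let $w_1,w_2$ be the lifts of $\XX$ and $z_1,z_2$ the lifts of $\OO$, numbered so that the lower arc lifts to arcs from $w_i$ to $z_i$. Then $\widetilde B$ is as in case (a) if the winding number of $L$ is even and as in case (b) if it is odd. So the two meanings of $m$ agree.

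As in \cite{OS05,Rob,GW10}, choose a Heegaard splitting in which the filling solid tori are boundary summands of the $\beta$-handlebody, and in which this handlebody meets $\widetilde B$ in the two lifts of the lower arc. We orient $\widetilde B$ accordingly. The surface $\Sigma$ contains disjoint once-punctured tori $T_c$, for $c\in\cX$, and annuli $N_j$. Their complement has two components, one containing $w_1,z_1$ and the other containing $w_2,z_2$. Each $T_c$ contains three curves $\beta_c^0,\beta_c^1,\beta_c^2$ that meet pairwise once. They cut it into two triangles and a hexagon containing the puncture.

Let $\bb^I$ consist of small Hamiltonian translates of the curves $\beta_c^{I_c}$ and of the cores of the $N_j$, with any two translates of the same curve meeting twice. Then $(\Sigma,\ba,\bb^I,\bw,\bz)$ is a diagram for $(Y_I,\widetilde B)$. We also allow coordinates $I_c>2$, reading the slope modulo $3$ and using new translates. From now on all tori carry $q$-structures. By Lemma~\ref{lem:twist}, this does not change the complex $C_I$ of the pair $(\ba,\bb^I)$, or any of the operators defined on it above.

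Let $\Theta_{IJ}$ be the generator of top Maslov degree for the pair $(\bb^I,\bb^J)$. Call $I\to J$ a \emph{step} if it raises one coordinate by $1$. Orient the curves so that $\Theta_{IJ}$ is odd for every step.

\begin{lemma}\label{lem:polygons}
The following hold over $\cR$.
\begin{enumerate}
\item The map $\mu^1$ vanishes for every pair $(\bb^I,\bb^J)$.
\item If $J_c\in\{I_c,K_c\}$ for all $c$, then $\mu^2(\Theta_{JK},\Theta_{IJ})=\pm\Theta_{IK}$.
\item If $I\to J\to K$ are steps in the same coordinate, then $\mu^2(\Theta_{JK},\Theta_{IJ})=0$.
\item If $I\to J\to K\to I'$ are steps in the same coordinate, then
\[
\mu^3(\Theta_{KI'},\Theta_{JK},\Theta_{IJ})=\pm\Theta_{II'}.
\]
\item For $r\geq3$, the map $\mu^r$ vanishes on the generators $\Theta$ along any $r$ consecutive steps inside $\{0,1,2\}^{\cX}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A polygon on the $\beta$-tori has $n_{w_i}=n_{z_i}$. If it counts over $\cR$, it therefore misses all basepoints and lies in $\prod T_c\times\prod N_j$. Each factor has a flat metric in which the curves are nearly straight. So the Maslov index is a sum of contributions from the factors, each depending only on the corners.

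Take the inputs listed in (2)--(5). Gluing embedded triangles shows that a factor contributes $0$ if its output is the top intersection point, and $1$ otherwise. The only exception is the factor in which the steps of (4) occur, which contributes one less. A rigid $(r+1)$-gon has index $2-r$. This proves (5), and shows that only the top generator can be an output in (2)--(4).

It also shows that these counts do not depend on the almost complex structures, since the homotopies comparing two choices count polygons of still lower index. We may therefore use the split structure. For a fixed conformal structure on the source, a polygon is then a tuple of polygons in the factors. As the Spin structures are products, the signs multiply, up to an overall sign determined by the corners.

Two translates of a curve have the same Spin structure. So the two bigons between them cancel, and their top intersection point acts as a unit, up to sign. This gives (1) and (2).

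In (3), the factor $T_c$ in which the steps occur contributes its two triangles. With Lie group structures these have the same sign. Indeed, the three curves can be oriented so that both inputs and the output are even, and the sign rule for polygons in a surface \cite[Section~7]{Sei11} then makes both triangles positive. The boundary of the difference of the triangles runs once around each of the three curves. Passing to the $q$-structures therefore multiplies the ratio of their signs by
\[
(-1)^{q(\beta_c^0)+q(\beta_c^1)+q(\beta_c^2)}=(-1)^{\beta_c^0\cdot\beta_c^1}=-1,
\]
and they cancel.

In (4), the factor $T_c$ contains exactly one rigid quadrilateral, as in \cite[Section~4]{OS05}. It comes from whichever of the two triangles has the top intersection point of the first and last curves on its side. This quadrilateral fixes the conformal structure. In each other factor, the signed count of quadrilaterals with a given generic conformal structure is $\pm1$, as one sees by degenerating them to pairs of triangles. So the total count is $\pm1$.
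\end{proof}

Divide $[0,2]^{\cX}$ into unit cubes. By Lemma~\ref{lem:polygons}(2), the products of the generators $\Theta$ along the two sides of a square differ by a sign $\rho$. The products along the six monotone paths through a $3$-cube are all nonzero, so associativity shows that $\rho$ is a $2$-cocycle. Since a $3$-cube has six faces, $-\rho$ is also a cocycle, and hence it is the coboundary of some signs $\epsilon_{IJ}$. By Lemma~\ref{lem:polygons}, the odd element
\[
\delta=\sum_{\text{steps }I\to J}\epsilon_{IJ}\Theta_{IJ}
\]
satisfies $\mu^r(\delta,\dots,\delta)=0$ for all $r$.

For a product $Q$ of intervals in $\{0,1,2\}$, define over $\cR$
\[
C(Q)=\bigoplus_{I\in Q}C_I,\qquad Dx=\sum_{r\geq1}\mu^r(\delta,\dots,\delta,x),
\]
using only the steps inside $Q$. The map $D$ is odd, and $D^2=0$ by \eqref{eq:Ainfty}. By (H3), $D$ preserves weights if each $v_i$ has weight $2$ and each $u_i$ has weight $-2$.

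\begin{lemma}\label{lem:cube}
Let $Q$ be a face of $\{0,1\}^{\cX}$, and let $I(Q)$ be obtained by setting its free coordinates equal to $2$. Then $C(Q)$ is homotopy equivalent to $C_{I(Q)}$ over $\cR$. The equivalence preserves weights and is homogeneous for the $\Z_2$-grading.
\end{lemma}

\begin{proof}
We first show that the complex $Z=C^0\oplus C^1\oplus C^2$ along a line of $\{0,1,2\}^{\cX}$ is contractible. Continue the line by three steps to get a second complex $Z'=C^3\oplus C^4\oplus C^5$. The formula for $D$ on the six terms has a component $H\colon Z\to Z'$. Put $G=D_{Z'}H+HD_Z$, a null-homotopic chain map.

By \eqref{eq:Ainfty}, $G$ is a signed sum of terms in which an inner operation is applied to consecutive generators $\Theta$. By Lemma~\ref{lem:polygons}(1) and (3), only inner operations with at least three inputs survive. So $G$ maps $C^i$ into $\bigoplus_{j\geq i+3}C^j$. By Lemma~\ref{lem:polygons}(4), its component $C^i\to C^{i+3}$ is, up to sign, the triangle map associated to a small Hamiltonian isotopy, which is a homotopy equivalence. Hence $G$ is a homotopy equivalence, and $Z$ is contractible.

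Now suppose that a product of intervals has a factor $\{0,1,2\}$. Its complex is an iterated extension of complexes like $Z$, so it is contractible. It is also the cone of a map between the two complexes in which that factor is replaced by $\{0,1\}$ and by $\{2\}$. These two are therefore homotopy equivalent. Applying this to each free coordinate of $Q$ in turn proves the lemma.
\end{proof}

\subsection{The spectral sequence}\label{subs:ss}
Filter $C(Q)$ by $|I|=\sum_cI_c$. Expand $D=D_0+u_1\Phi+v_1\Psi+\cdots$ as in Subsection~\ref{subs:action}, and define $e$ and $f$ by \eqref{eq:ef}. These maps preserve the filtration and commute with $D_0$. Their components $C_I\to C_I$ are the maps of Theorem~\ref{thm:action} for $(Y_I,\widetilde B)$.

We need one more family of operators. Let $p$ be a point of $\cD$ away from the crossings. Take the meridian at $p$, joined to $\XX$ by a path above the diagram. It lifts to a path in $Y^\circ$ from $w_1$ to $w_2$, which we homotope to a path $\zeta_p$ in $\Sigma$. Set $u_1=u_2=0$, define $X_{\zeta_p}$ like $D$ with the extra factor $\partial_\alpha\psi\cdot\zeta_p$, and put $R_p=X_{\zeta_p}\sigma$. Polygons on the $\beta$-tori have no $\alpha$-boundary, so inserting this factor in \eqref{eq:Ainfty} shows that $R_p$ commutes with $D$.

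Let $H_I$ be the homology of $C_I$ after setting $u_1=u_2=0$ and $v_1=v_2=v$.

\begin{lemma}\label{lem:E1}
For $I\in\{0,1\}^{\cX}$ there are weight-preserving isomorphisms of $\Z[v]$-modules $H_I\cong F(I)\otimes\Z[v]$ with the following properties.
\begin{enumerate}
\item At $v=1$, the map $R_p$ is right multiplication by the circle through $p$.
\item At $v=0$, the maps $e$ and $f$ are given by \eqref{eq:GW}.
\item Along each edge of the cube, the map induced by $D$ is, up to sign, the corresponding component of $\partial_0+v\partial_-$.
\end{enumerate}
\end{lemma}

Since $H_I$ is free, specializing $v$ commutes with taking homology, so these statements make sense. We postpone the proof to the next subsection and first deduce the main theorem.

\begin{theorem}\label{thm:main}
Let $L$ be a nonempty annular link with diagram $\cD$, and let $R$ be a commutative ring. There is a spectral sequence of $\gl$ representations whose $E_1$ page is the odd annular Khovanov complex of $\cD$ over $R$, for some edge assignment, and for which
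\[
E_2=\AKh(L;R)\ \Longrightarrow\ \HFK(Y(L),\widetilde B;R).
\]
The action on $E_2$ is that of \cite{GW}, and all differentials commute with the action. The page $E_\infty$ is the associated graded of a finite filtration by subrepresentations of the representation of Theorem~\ref{thm:action}, where $\widetilde B$ carries the basepoints $w_1,w_2,z_1,z_2$.
\end{theorem}

\begin{proof}
Carry out the construction of Subsection~\ref{subs:cube} for the diagram $\cD^+$ of Lemma~\ref{lem:rigid}. Lemma~\ref{lem:E1}(3) attaches a sign to each edge of its cube. At $v=1$, the signed sum of the maps $F_M$ and $F_\Delta$ is the first differential of a spectral sequence, so it squares to zero. By Lemma~\ref{lem:rigid}, the signs form an edge assignment. They restrict to an edge assignment on the face $Q$ that corresponds to $\cD$.

Now set all variables in $C(Q)$ to zero and tensor with $R$. The filtration is finite, and $e$ and $f$ are filtered chain maps, so they act on the resulting spectral sequence. The homology of each vertex is free over $\Z$. Hence Lemma~\ref{lem:E1} identifies $E_1$, together with its differential, weights and operators, with the odd annular complex over $R$. The relations of $\gl$ hold on $E_1$, and so they hold on every later page.

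By Lemma~\ref{lem:cube}, the spectral sequence converges to $\HFK(Y(L),\widetilde B;R)$. The equivalence in that lemma is defined over $\cR$, so by \eqref{eq:natural} it intertwines $\Phi$ and $\Psi$ on homology. It therefore intertwines $e$ and $f$ up to a common sign, which we remove as in Subsection~\ref{subs:reps}.
\end{proof}

\begin{remark}
One cannot omit the passage to the associated graded. Let $L$ be the closed $2$-braid with one crossing whose $0$-resolution has two essential circles. Then $\AKh(L)$ has rank four, and $e$ and $f$ have the same image, spanned by $a_1-a_2$. Here $\widetilde B$ is a Hopf link in $S^3$, so the spectral sequence collapses. But in the genus zero diagram of the Hopf link, $w_1$ and $z_1$ lie in opposite bigons, so the images of $e$ and $f$ on $\HFK$ are spanned by different generators.
\end{remark}

\subsection{Identification of the first page}\label{subs:E1}
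Fix $I\in\{0,1\}^{\cX}$, and suppose that $L_I$ has $n$ circles. Then $Y_I\cong\#^{n-1}S^1\times S^2$. The group $\pi_1(S^3-L_I,\XX)$ is free on the meridians reached from above, one for each circle, and their squares lift to null-homotopic loops in $Y_I$. So the class of $\zeta_p$ depends only on the circle through $p$, and these classes give an identification
\[
H_1(Y_I,\bw)=V(I).
\]
For a circle $a$, either orientation of its meridian lifts to $a$ when started at $w_1$, and to $-a$ when started at $w_2$.

By (H2), the operators $R_p$ make $\HF(Y_I,\bw)$ a free right $F(I)$-module of rank one. Choose a generator $1_I$ of top Maslov degree, and identify $\omega\in F(I)$ with $1_I\cdot\omega$.

\begin{proof}[Proof of Lemma~\ref{lem:E1}]
\emph{Weights.} By (H1) and (H2), we may compute $H_I$ and the maps $R_p$ in any Heegaard diagram for $(Y_I,\widetilde B)$. Shrink the trivial circles, innermost first, and carry them over the other circles until they lie side by side near $\XX$. This preserves the meridians reached from above.

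Divide each circle into two arcs, push one above $S^2$ and the other below, and let $\Sigma'$ be the double cover of $S^2$ branched at the $2n$ endpoints. The upper and lower arcs lift to curves $\ba'$ and $\bb'$ that form a Heegaard diagram for $(Y_I,\widetilde B)$, as in \cite{Man}. The covering involution $\iota$ reverses every attaching curve. So a periodic domain $P$ missing $\bw$ or $\bz$ satisfies $P+\iota P=0$, and the diagram is admissible.

There are exactly $2^n$ generators, and this is the rank of $\HF(Y_I,\bw)$. So the differential vanishes at $v=1$, and by homogeneity it vanishes over $\Z[v]$. Thus $H_I$ is the free $\Z[v]$-module on the generators, and $1_I$ is one of them up to sign.

Consider strips with $n_{\bw}=0$. The regions containing $\bw$ separate the curves lying over each trivial circle from all the others. For a suitable almost complex structure, a strip of index one is therefore either one of the two bigons over a trivial circle, or is supported over the disks $\Omega_i$ that are bounded by the essential circles and contain $\OO$.

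A bigon has $n_{\bz}=0$. For a class $\psi$ of the second kind, we use Lipshitz's formula \cite{Lip}, which expresses the index as the Euler measure plus the point measures at the two generators. If $\Omega_i$ contains $j$ circles in its interior, then its preimage has Euler measure $1-2j$, and it has point measure $j+\frac12$ at every generator. The three terms add up to $2$, which is also the value of $n_{\bz}$ on this preimage. Now $\psi+\iota\psi$ is a linear combination of these preimages, and $\iota$ fixes the generators. Hence the index of $\psi$ equals $n_{\bz}(\psi)$.

The class of a circle $a$ is represented by a path that meets $\ba'$ only in the curve over $a$. It follows that, at $v=1$, multiplication by a trivial circle preserves the weight, and multiplication by an essential circle lowers it by exactly $2$. By the symmetry in (H3), $1_I$ has weight $n_e$. So our identification of $F(I)$ with the span of the generators preserves weights. This gives the isomorphism $H_I\cong F(I)\otimes\Z[v]$ and proves (1).

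From here on we use the original diagram. Note that a weight-homogeneous $\Z[v]$-linear map between the modules $H_I$ is determined by its weight and its value at $v=1$.

\smallskip
\emph{The operator $f$.} Let $\lambda$ be a path in $\Sigma$ that goes from $w_1$ to $z_1$ avoiding $\bb^I$, and then to a point of $\bw$ avoiding $\ba$. For every strip $\psi$,
\[
\partial_\alpha\psi\cdot\lambda=n_{z_1}(\psi)-n_{w_1}(\psi).
\]
Hence $X_\lambda=v\Psi_v$ over $\Z[v]$, where $\Psi_v$ has weight $-2$ and reduces to $\Psi$ at $v=0$.

The path $\lambda$ represents the lift of $B$ that starts at $w_1$. The loop $B$ passes under the diagram from $\XX$ to $\OO$ and returns over it. It is thus the product of the meridians of $a_1,\dots,a_{n_e}$, in this order, and its lift has class $a_1-a_2+\dots=b_I$. So $\Psi_v\sigma$ is right multiplication by $b_I$ at $v=1$. That map already has weight $-2$, so the same formula holds at $v=0$.

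\smallskip
\emph{The operator $e$.} In the differential $d$ of the pair $(\ba,\bb^I)$, before passing to $\cR$, set $u_2=0$ and $v_1=v_2=v$. Let $\Phi_v$ be the coefficient of $u_1$. It has weight $2$ and reduces to $\Phi$ at $v=0$. Since $\omega_\alpha=\omega_\beta$ when $v_1=v_2$, it acts on $H_I$.

Let $E$ be the value of $-\kappa\Phi_v\sigma$ at $v=1$. The coefficient of $u_1$ in the last formula of Lemma~\ref{lem:curvature} shows that $\Phi_vX_{\zeta_p}+X_{\zeta_p}\Phi_v=\kappa$ on homology at $v=1$. Equivalently, $ER_p+R_pE=1$. Moreover $E(1_I)=0$, because $E$ raises the Maslov degree. Therefore
\[
E(1)=0,\qquad E(\omega\wedge a)=\omega-E(\omega)\wedge a
\]
for every circle $a$. The terms of $E$ that remove an essential circle have weight $2$. Those that remove a trivial circle have weight $0$, and so they carry a factor of $v$ in $\Phi_v$. Setting $v=0$ leaves the formula in \eqref{eq:GW}. This proves (2).

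\smallskip
\emph{Edge maps.} Let $I\to J$ be an edge in the direction $c$, and let $T\colon F(I)\to F(J)$ be the induced map at $v=1$. Since $D$ preserves weights, it is enough to show that $T$ is $\pm F_M$ or $\pm F_\Delta$. All three maps commute with every $R_p$, so it is enough to compute $T(1)$.

We claim that $T(1)$ is homogeneous in the exterior algebra. Let $M$ be the complement in $Y_I$ of the solid torus at $c$. The kernel of $H_1(\partial M;\Q)\to H_1(M;\Q)$ is a line. Since $b_1(Y_I)\neq b_1(Y_J)$, this line is spanned by one of the two filling slopes. So only one of the curves $\beta_c^0,\beta_c^1$ can occur in the boundary of a periodic domain of $(\ba,\bb^I,\bb^J)$, and every such domain is a sum of doubly periodic domains. If they miss $\bw$, these have index zero in the torsion $\mathrm{Spin}^c$ structures, which carry all the homology. Hence $T$ shifts the Maslov degree by a constant, and the claim follows.

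Let $n$ now be the larger of the numbers of circles in $I$ and $J$. By Lemma~\ref{lem:cube}, the cone along this edge computes $\HF(\,\cdot\,,\bw)$ for the double-branched cover of a link with a one-crossing diagram. That link is an unlink with $n-1$ components, so the homology of the cone is free of rank $2^{n-1}$. The groups $F(I)$ and $F(J)$ have ranks $2^n$ and $2^{n-1}$, in some order. It follows that $T$ has rank $2^{n-1}$ and that its cokernel is torsion-free.

For a merge, $T$ is thus surjective. So $T(1)$ is a homogeneous generator of the module $F(J)$, which forces $T(1)=\pm1$.

For a split into $a_1$ and $a_2$, choose points $p_1,p_2$ on the two new circles. They lie on the same circle of $I$, so $T(1)\wedge(a_1-a_2)=T(R_{p_1}1-R_{p_2}1)=0$. Hence $T(1)$ is divisible by $a_1-a_2$. Since $T$ is injective on the top exterior power of $V(I)$, which has degree $n-1$, the degree of $T(1)$ is one. Since the cokernel is torsion-free, $T(1)=\pm(a_1-a_2)$. This proves (3).
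\end{proof}

Keeping the variable $v$ gives a filtered version of the spectral sequence. Recall that the weight filters both the odd Khovanov complex of $\cD$ and the complex $\CF(Y(L),\bw)$.

\begin{theorem}\label{thm:filtered}
For every integer $s\equiv m\pmod 2$, there is a spectral sequence over $\Z$ whose $E_1$ page is the subcomplex $\{k\leq s\}$ of the odd Khovanov complex of $\cD$, and which converges to the homology of the subcomplex $\{k\leq s\}$ of $\CF(Y(L),\bw)$. These spectral sequences are compatible with the inclusions as $s$ increases. For large $s$ one obtains
\[
E_2=\mathrm{Kh}_{odd}(L)\ \Longrightarrow\ \HF(Y(L)\#S^1\times S^2).
\]
Right multiplication by the circle through a point $p$ extends to a map of this spectral sequence, which converges to the homology action $X_{\zeta_p}\sigma$.
\end{theorem}

\begin{proof}
Take $C(Q)$ as in the proof of Theorem~\ref{thm:main}, and set $u_1=u_2=0$ and $v_1=v_2=v$. That proof identifies the first page with $\bigl(\bigoplus_I F(I)\otimes\Z[v],\ \partial_0+v\partial_-\bigr)$, and Lemma~\ref{lem:cube} identifies the limit. In a free graded complex over $\Z[v]$, setting $v=1$ identifies the summand of weight $s$ with the subcomplex $\{k\leq s\}$, and multiplication by $v$ becomes the inclusion. This proves the first three statements.

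The maps $R_p$ are filtered chain maps, and Lemma~\ref{lem:E1}(1) describes them on the first page. They are also defined on the contractible cones in the proof of Lemma~\ref{lem:cube}. So the equivalence of that lemma intertwines the maps $X_{\zeta_p}$ on homology, and it intertwines $\sigma$ once we use it to normalize the $\Z_2$-grading of the limit.
\end{proof}

\begin{remark}
Up to parity conventions, the maps $R_p$ on $E_2$ are the dot maps with which Migdail and Wehrli \cite{MW} make odd Khovanov homology a module over the exterior algebra on the first homology of the double-branched cover. Theorem~\ref{thm:filtered} connects that combinatorial action with the homology action on Floer homology.
\end{remark}

\end{document}
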